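\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{definition}{Definition}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\title{An Exact Integrability Condition\\ in the Return Times Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the distributions of $f$ for which Bourgain's Return Times
Theorem holds against all $g$ with a prescribed, rapidly decaying tail.
For instance, every $f\geq0$ with a given distribution is good for
$\exp(L^a)$ if and only if
$$\int f\,(\log\log(4+f))^{1/a}\,d\mu<\infty .$$
The same proof shows that the theorem holds for pairs of functions in
$L(\log L)^{2+\varepsilon}$, and that for $f\in L^1$ the space $L^\infty$
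cannot be enlarged to any Orlicz space.
\end{abstract}

\section{Introduction}

Throughout, $(X,\mu,T)$ and $(Y,\nu,S)$ are invertible measure preserving
systems on standard probability spaces, and $\log$ is taken in base $2$. Put
$$A_N(f,g)(x,y)=\frac1N\sum_{n=1}^N f(T^nx)g(S^ny),\qquad
M_x(f,g)(y)=\sup_N|A_N(f,g)(x,y)|.$$

\begin{definition}
Let $\mathcal Y$ be a class of functions, such as $L^q$. A function $f$ on
$X$ is {\em good for} $\mathcal Y$ if there is a set $X_f$ of full measure
with the following property. Whenever $x\in X_f$, $(Y,\nu,S)$ is a system and
$g\in\mathcal Y(\nu)$, the averages $A_N(f,g)(x,y)$ converge for a.e.\ $y$.
\end{definition}

Bourgain's Return Times Theorem \cite{BFKO}, \cite{R} says that every bounded
$f$ is good for $L^1$. By H\"older's inequality every $f\in L^p$ is then good
for $L^q$ when $1/p+1/q=1$. Through their solution of the $L^1$ counting
problem, Assani, Buczolich and Mauldin \cite{ABM} found an integrable $f$ that
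is not good for $L^1$. In the other direction, duality was broken by Demeter,
Lacey, Tao and Thiele \cite{DLTT} for $p>1$, $q\geq2$, and by Demeter \cite{D}
for $p,q>1$ with $1/p+1/q<3/2$. See \cite{AP} for a survey. These results
leave the question of what takes the place of duality.

\medskip\noindent{\bf Return Times Problem I.} {\em Given $\mathcal Y$, for
which distributions is every $f$ with that distribution good for
$\mathcal Y$?}\medskip

We describe $\mathcal Y$ by its tail. For a nondecreasing
$\gamma:[1,\infty)\to[1,\infty)$, let $L_\gamma$ consist of the functions $g$
such that, for some constant $C$,
$$\nu\{|g|>C\gamma(s)\}\leq 1/s\qquad\text{for all }s\geq1 .$$
Thus $\gamma(s)=s^{1/q}$ gives weak $L^q$, and $\gamma(s)=\log^{1/a}(2s)$ gives
$\exp(L^a)$. Our main result solves the problem for classes of the second kind.

\begin{theorem}\label{th1}
Suppose that $\sup_{s\geq1}\gamma(s^2)/\gamma(s)<\infty$, and let $F\geq0$ be an
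integrable random variable. Every $f$ distributed as $F$, in every system, is
good for $L_\gamma$ if and only if
\begin{equation}\label{crit}
\E\,\big[F\,\gamma(\log(2+F))\big]<\infty .
\end{equation}
\end{theorem}

Duality would ask for $\E[F\gamma(2+F)]<\infty$. So the true partner of
$\exp L$ is $L\log\log L$ and not $L\log L$, and the partner of the subgaussian
functions is $L\sqrt{\log\log L}$. For larger classes we have the next two
theorems.

\begin{theorem}\label{th2}
Let $f\in L(\log L)^\alpha$.
\begin{enumerate}
\item[(a)] If $\alpha,\beta>2$, then $f$ is good for $L(\log L)^\beta$.
\item[(b)] If $1<q<\infty$ and $\alpha>2/q$, then $f$ is good for $L^q$.
\end{enumerate}
\end{theorem}

Part (a) includes all pairs $(L^p,L^q)$ with $p,q>1$.

\begin{theorem}\label{th3}
Let $\gamma$ be any nondecreasing function as above and let $0<\kappa<1/2$.
Suppose that $F\geq0$ is integrable and
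$\E[F\gamma(\log^\kappa(2+F))]=\infty$. Then there are ergodic rotations
$(X,\mu,T)$ and $(Y,\nu,S)$ of compact groups, and an $f$ distributed as $F$,
such that for a.e.\ $x$ some nonnegative $g\in L_\gamma(\nu)$ satisfies
$$\limsup_N A_N(f,g)(x,y)=\infty\qquad\text{for a.e. }y.$$
\end{theorem}

In particular, for each unbounded $\gamma$ some integrable $f$ is not good for
$L_\gamma$. Every Orlicz space defined by a finite Young function contains such
an $L_\gamma$. Taking powers for $\gamma$, we also see that (a) fails for
$\alpha<1/2$ and (b) fails for $\alpha<1/(2q)$. We have not closed the gap
between these exponents and those of Theorem \ref{th2}. The gap disappears in
Theorem \ref{th1} because there $\gamma$ does not distinguish one power of the
logarithm from another.

The positive results depend on a quantitative form of the question.

\medskip\noindent{\bf Return Times Problem II.} {\em How large can $M_x(f,g)$
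be, in terms of the means and the suprema of $f$ and $g$, if $g$ may depend on
$x$?}\medskip

\begin{theorem}\label{th4}
Let $\lambda,\sigma\geq2$ and $0\leq f\leq\lambda$. There is a measurable $W$ on
$X$ with
$$\int W\,d\mu\leq C\log\lambda\,\log\sigma\,\log(\lambda\sigma)
\Big(\frac1\lambda+\int f\,d\mu\Big),$$
where $C$ is absolute, such that for every $x$, every system $(Y,\nu,S)$ and
every $0\leq g\leq\sigma$,
$$\int M_x(f,g)\,d\nu\leq W(x)\Big(\frac1\sigma+\int g\,d\nu\Big).$$
\end{theorem}

The closest earlier work is that of Alves and Grafakos \cite{AG}, who proved an
estimate with a loss of a power of the logarithm for the bilinear maximal
function. Our Lemma \ref{select} adapts their selection of intervals to a second
function that depends on $x$. Where they go on to use sumsets, we decompose the
matrix $f(y-a)$ into rectangles. The idea of such a decomposition comes from the
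spread sets and matrices of \cite{KM}, \cite{KLM} and \cite{AFKLM}. The
counterexample uses the familiar device of testing equality by a short hash. Its
exponent $1/2$ is the one in Konyagin's divergent Fourier series \cite{K}.

Section \ref{sec2} contains the proof of Theorem \ref{th4}, and Section
\ref{sec3} that of Theorem \ref{th3}. Theorems \ref{th1} and \ref{th2} are
deduced in Section \ref{sec4}. In Section \ref{sec5} we return to the counting
problem.

\section{Proof of Theorem \ref{th4}}\label{sec2}

We work on $\Z_N$, $N=2^m$, identified with $\{0,\dots,N-1\}$. The symbols $\E$
and $\PP$ refer to uniform measure, and $|\cdot|$ is cardinality. The notation
$\lesssim$ hides an absolute constant. For a function $G$ and a set $B$ we write
$G(B)=\sum_B G$.

\subsection{Rectangles}

A {\em square} is a product $Q=I\times J\subset\Z_N^2$ of dyadic intervals of
equal length. A {\em rectangle} is a product $R=A\times B$ of arbitrary sets.
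Given $0<\theta\leq1/2$ and $R\subset Q$, put
$$|R|_Q=|R|^{1-\theta}|Q|^\theta .$$

\begin{lemma}\label{rect}
Let $F:\Z_N^2\to[0,\lambda]$ have mean at most $1$, where $\lambda\geq2$. There is
a finite list of squares $Q_p$, rectangles $R_p\subset Q_p$ and integers
$j_p\geq0$ such that
\begin{equation}\label{mass}
\sum_p2^{j_p}|R_p|_{Q_p}\leq(1+\log\lambda)N^2 ,
\end{equation}
and, for every square $Q$ and every rectangle $R\subset Q$,
\begin{equation}\label{spread}
F(R)\leq\sum_{p:\,Q_p\supset Q}2^{j_p+1}|R\cap R_p|_Q .
\end{equation}
\end{lemma}

\begin{proof}
Give every point the level $0$ and start the list with $Q_p=R_p=\Z_N^2$, $j_p=0$.
Go through the squares in order of decreasing size. At the square $Q$ repeat the
following step as long as possible. Find $j$ and a rectangle $R\subset Q$ such
that the points of $R$ whose present level is $j$ have $F$-mass greater than
$2^{j+1}|R|_Q$. Raise those points to level $j+1$, and add $(Q,R,j+1)$ to the
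list.

Such a step requires $\lambda|R|>2^{j+1}|R|$. Hence no point is raised more than
$\log\lambda$ times, and the process ends. Each added term of the sum in
\eqref{mass} is less than the mass raised at that step. This proves \eqref{mass}.

Now consider the moment at which we finish with $Q$. Each point of $Q$ lies in
some $R_p$ such that $Q_p\supset Q$ and $j_p$ is the level of the point. Since no
further step is possible, the points of level $j_p$ in the rectangle $R\cap R_p$
have mass at most $2^{j_p+1}|R\cap R_p|_Q$. Summing over $p$ gives
\eqref{spread}.
\end{proof}

Fix $p$ and write $R_p=A\times B$. For $Q=I\times J\subset Q_p$ put
$$\alpha_Q=\frac{|A\cap I|}{|I|},\qquad \beta_Q=\frac{|B\cap J|}{|J|},\qquad
w(Q)=|Q|(\alpha_Q\beta_Q)^{1-\theta}.$$
If $w(Q_0)>0$, the {\em children} of $Q_0$ are the maximal squares
$Q\subset Q_0$ for which one of the ratios $\alpha_Q/\alpha_{Q_0}$,
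$\beta_Q/\beta_{Q_0}$ lies outside $[1/2,2]$. If $w(Q_0)=0$ there are no
children. Let $\mathcal S_p$ consist of $Q_p$ and all its descendants.

\begin{lemma}\label{stop}
$\displaystyle\sum_{Q_0\in\mathcal S_p}w(Q_0)\lesssim\theta^{-1}|R_p|_{Q_p}$.
\end{lemma}

\begin{proof}
Let $w(Q_0)>0$. Let $\pi$ be the proportion of $Q_0$ covered by its children, and
let $w'(Q_0)$ be the sum of $w$ over them. Follow the squares containing a random
point of $Q_0$ until a child or a single point is reached. Let $U,V\in[0,4]$ be
the final values of the two ratios.

At each step the increments of the two ratios are conditionally independent and
have mean zero. So $\E\, UV=1$. If their conditional variances are $v,v'$, the
expected square of the product grows at that step by at least $(v+v')/4$, because
both ratios were at least $1/2$. Therefore
$$\E(UV-1)^2\geq\tfrac14\E\big[(U-1)^2+(V-1)^2\big]\geq\pi/16 .$$
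By Taylor's formula $u^{1-\theta}\leq1+(1-\theta)(u-1)-c\theta(u-1)^2$ on
$[0,16]$, with $c>0$ absolute. It follows that
$$w'(Q_0)\leq w(Q_0)\,\E(UV)^{1-\theta}\leq(1-c\theta\pi/16)\,w(Q_0).$$
Also $w'(Q_0)\leq16\pi w(Q_0)$. These two bounds give
$w'(Q_0)\lesssim\theta^{-1}(w(Q_0)-w'(Q_0))$. When we sum over $\mathcal S_p$ the
differences telescope to $w(Q_p)=|R_p|_{Q_p}$.
\end{proof}

\subsection{Few scales}

For $2^k\leq N/4$ set
$$B_k(f,g)(x,z)=2^{-k}\sum_{|n|\leq2^k}f(x+n)g(z+n).$$

\begin{lemma}\label{few}
Let $\lambda,\sigma\geq2$ and $K\geq1$. Let $0\leq f\leq\lambda$ and
$0\leq g_x\leq\sigma$, $x\in\Z_N$, be functions on $\Z_N$ of mean at most $1$.
For each $x$ let $E_{k,x}$, $2^k\leq N/4$, be disjoint sets such that
\begin{equation}\label{K}
\sum_k\PP_z\big([z,z+2^k)\cap E_{k,x}\neq\emptyset\big)\leq K .
\end{equation}
Then
\begin{equation}\label{form}
\E_{x,z}\sum_k\I_{E_{k,x}}(z)B_k(f,g_x)(x,z)
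\lesssim\log\lambda\,\log\sigma\,\log(K\sigma).
\end{equation}
\end{lemma}

\begin{proof}
Take $\theta=1/\log(4K\sigma)$, so that $K^\theta,\sigma^\theta\leq2$. Apply
Lemma \ref{rect} to $F(a,y)=f(y-a)$. In \eqref{form} replace $z$ by $a+z$,
average also over $a\in\Z_N$, and substitute $y=a+x+n$. With $x,z$ fixed,
abbreviate
$$G(y)=g_x(y+z-x),\qquad E_I=I\cap(E_{k,x}-z)\quad\text{when }|I|=2^k,$$
and let $E_I$ be empty when $|I|>N/4$. Note that $\E_zG(y)\leq1$ for all $x,y$.

Say that $Q=I\times J$ is {\em near} $x$ if it contains a point $(a,y)$ with $y$
at cyclic distance at most $|I|$ from $a+x$. A square is near at most $4|I|$
values of $x$. Given $I$ and $x$, at most four squares $I\times J$ are near $x$.
If a square is near $x$, so is every larger square containing it. The left side
of \eqref{form} is at most
$$N^{-2}\sum_x\E_z\sum_{Q\text{ near }x}\frac1{|I|}
\int_0^\sigma F\big(E_I\times(J\cap\{G>s\})\big)\,ds .$$
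We estimate the integrand by \eqref{spread}. For $R_p=A\times B$, H\"older's
inequality gives
$$\int_0^\sigma|B\cap J\cap\{G>s\}|^{1-\theta}ds\leq2\,G(B\cap J)^{1-\theta}.$$
So, by \eqref{mass}, it is enough to prove for each $p$ that
\begin{equation}\label{piece}
\sum_x\E_z\sum_{\substack{Q\subset Q_p\\ Q\text{ near }x}}|I|\,r_Q^{1-\theta}
\lesssim\frac{\log\sigma}{\theta}|R_p|_{Q_p},
\qquad r_Q=\frac{|A\cap E_I|\,G(B\cap J)}{|I|^2}.
\end{equation}

Fix $Q_0=I_0\times J_0\in\mathcal S_p$, and write $\alpha=\alpha_{Q_0}$,
$\beta=\beta_{Q_0}$. Let $\sum'$ run over the squares near $x$ that lie in $Q_0$
but in none of its children. We may assume $\alpha\beta>0$, since otherwise all
these $r_Q$ vanish. Comparing $r_Q$ with $\alpha\beta/K$, we get
\begin{equation}\label{split}
r_Q^{1-\theta}\leq2(\alpha\beta)^{-\theta}r_Q
+\frac2K(\alpha\beta)^{1-\theta}\,\I_{\{E_I\neq\emptyset\}} .
\end{equation}
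For the second term, \eqref{K} gives
\begin{equation}\label{second}
\E_z{\sum}'|I|\,\I_{\{E_I\neq\emptyset\}}\leq4K|I_0| .
\end{equation}

For the first term, let $G^\sharp(a)$ be the largest value of $G(B\cap J)/|J|$
over the squares of $\sum'$ with $a\in I$, or $0$ if there are none. The sets
$E_I$ are disjoint, so
$${\sum}'|I|r_Q\leq4\sum_{a\in A\cap I_0}G^\sharp(a).$$
We have $G^\sharp\leq2\sigma\beta$. The set $\{G^\sharp>s\}$ is a disjoint union
of intervals $I$ with $|A\cap I|\leq2\alpha|I|$. For each of them, $I+x$ lies in
the concentric fivefold enlargement of a dyadic $J\subset J_0$ with
$G(B\cap J)>s|J|$. Using the maximal such $J$ we obtain
$$|A\cap\{G^\sharp>s\}|\leq10\,\alpha\,G(B\cap J_0)/s .$$
Integrate this over $\beta\leq s\leq2\sigma\beta$, and use the bound
$\alpha|I_0|$ for $s<\beta$. Since $\E_zG(B\cap J_0)\leq\beta|I_0|$, the result is
\begin{equation}\label{first}
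\E_z{\sum}'|I|r_Q\lesssim\alpha\beta|I_0|\log\sigma .
\end{equation}

The sum $\sum'$ is empty unless $Q_0$ is near $x$, which happens for at most
$4|I_0|$ values of $x$. Hence \eqref{split}, \eqref{second} and \eqref{first}
give
$$\sum_x\E_z{\sum}'|I|r_Q^{1-\theta}\lesssim w(Q_0)\log\sigma .$$
Now \eqref{piece} follows from Lemma \ref{stop}.
\end{proof}

\subsection{Selection of scales}

This subsection follows the method of \cite[Section 4]{AG}.

Let $I_k(x)$ be the dyadic interval of length $2^k$ containing $x$. A scale $k$,
$1\leq k\leq m-2$, is {\em admissible} for $(x,z)$ if $x$ and $z$ lie in the left
halves of $I_k(x)$ and $I_k(z)$. In that case
$$D_k=\{n\in\Z:x+n\in I_k(x),\ z+n\in I_k(z)\}$$
is an interval with at most $2^k$ points that contains $0,\dots,2^{k-1}$. Here the
additions are in $\Z$. We put
$$H_k(f,g)(x,z)=\E_{n\in D_k}f(x+n)g(z+n).$$
A family of sets $\cA(x,z)$ of admissible scales is {\em local} if
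$\{z:k\in\cA(x,z)\}$ is a union of dyadic intervals of length $2^{k-1}$, for all
$x$ and $k$. A maximum over the empty set is $0$.

\begin{lemma}\label{select}
Let $f$ and $g_x$, $x\in\Z_N$, take values in $[0,1]$, and write
$H_k=H_k(f,g_x)(x,z)$. For $0<t_0\leq1/2$ there is a local family with
$|\cA(x,z)|\lesssim t_0^{-12}$ and
$$\E_{x,z}\max_{k\text{ admissible}}H_k\leq\E_{x,z}\max_{k\in\cA(x,z)}H_k+Ct_0 .$$
\end{lemma}

\begin{proof}
Fix $0<t\leq1/2$, and put $\delta=t^8$, $\tau=t^{19}$, $e(u)=e^{2\pi iu}$.

{\em Approximation.} We attach a trigonometric polynomial $P_I$ to each dyadic
interval $I$. Start from the polynomial $P$ of the parent interval, or from $0$ if
$I=\Z_N$. As long as there is a $\xi\in\T$ for which
$a=\E_{u\in I}(f-P)(u)e(-\xi u)$ has modulus greater than $\delta$, add the term
$ae(\xi u)$ to $P$. This lowers $\E_I|f-P|^2$ by $|a|^2$, so the process stops.

Let $b(I)$ be the sum of $|a|^2$ over all terms of $P_I$, inherited or new. Terms
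with equal frequencies are kept separate. The mean of $\E_I|f-P_I|^2+b(I)$ is the
same in every generation of intervals, so $\E_xb(\{x\})\leq1$. In the same way we
obtain $P'_J$ and $b'(J)$ from $g_x$, but we write the terms of $P'_J$ as
$ae(-\xi u)$.

Call $k$ {\em tame} for $(x,z)$ if $b(I_k(x))+b'(I_k(z))\leq1/t$. Every scale above
a tame one is tame, and with probability at least $1-2t$ all scales are tame. Let
$\Lambda_k$ be the joint list of the terms of $P_{I_k(x)}$ and $P'_{I_k(z)}$, with
coefficients $a_i$ and frequencies $\xi_i$. This list grows as $k$ decreases. For
tame $k$,
\begin{equation}\label{list}
|\Lambda_k|\leq t^{-17},\qquad\sum_{i\in\Lambda_k}|a_i|\leq t^{-9}.
\end{equation}
For $I=I_k(x)$ and the normalized $L^2$ norm on $I$ we then have
$\|P_I\|^2\leq\|P_I\|+\delta t^{-9}$, whence $\|P_I\|\leq2/t$. The same holds for
$P'_J$ with $J=I_k(z)$.

For tame admissible $k$ let $\widetilde H_k=H_k(P_I,P'_J)(x,z)$. Then
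$$H_k-\widetilde H_k=H_k(f-P_I,g_x)+H_k(P_I,g_x-P'_J).$$
As a function of $z$, each term is $|D_k|^{-1}$ times the correlation of a
function supported on $I$ with one supported on $J$. In each term one of these two
functions has Fourier transform bounded by $\delta2^k$. By Plancherel's theorem,
for fixed $x$,
\begin{equation}\label{error}
\text{the mean of }|H_k-\widetilde H_k|^2\text{ over the left half of $J$ is }
\lesssim\delta^2t^{-2}=t^{14}.
\end{equation}

{\em Runs.} An interval $[k,k']$ of tame scales is {\em quiet} if there is a
sublist $\Lambda^0\subset\Lambda_{k'}$ such that
$\sum_{\Lambda_k\setminus\Lambda^0}|a_i|\leq t^2$ and no two frequencies of
$\Lambda^0$ have their distance in $[\tau2^{-k'},\tau^{-1}2^{-k}]$. We claim that
then
\begin{equation}\label{quiet}
|\widetilde H_l-\widetilde H_{l'}|\lesssim t
\qquad\text{for admissible }l,l'\in[k,k'].
\end{equation}
Indeed, deleting the terms outside $\Lambda^0$ changes each of the two averages by
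$O(t^2\cdot t^{-1})$, by the $L^2$ bounds. What remains of $\widetilde H_l$ is a sum
of terms
$$a_ia_{i'}\,e(\xi_ix-\xi_{i'}z)\,\E_{n\in D_l}e((\xi_i-\xi_{i'})n).$$
The last factor is either $1+O(\tau)$ for both $l$ and $l'$, or $O(\tau)$ for both.
By \eqref{list} the total difference is $O(\tau t^{-18})=O(t)$.

Divide the tame scales into {\em runs}, starting from the top. A run beginning at
$k'$ is continued downwards as long as $[k,k']$ is quiet. The first $k<k'$ for which
this fails begins the next run. We claim that there are $O(t^{-12})$ runs.

Let $\Lambda$ be the list at the lowest tame scale. Let $n_i(r)$ be the number of
its terms whose frequency is within $r$ of $\xi_i$. Suppose that consecutive runs
begin at $k'$ and $k$, and put
$$r_1=\tau2^{-k'}/3,\qquad r_2=2\tau^{-1}2^{-k}.$$
Remove from $\Lambda_{k'}$ every $i$ with $n_i(r_2)\geq2n_i(r_1)$. If two
frequencies have their distance in $[\tau2^{-k'},\tau^{-1}2^{-k}]$, their
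$r_1$-neighborhoods are disjoint, and both lie in the $r_2$-neighborhood of either
one. So at least one of the two is removed. As $[k,k']$ is not quiet, the removed
terms and those of $\Lambda_k\setminus\Lambda_{k'}$ together have
$\sum|a_i|>t^2$.

A given term belongs to $\Lambda_k\setminus\Lambda_{k'}$ for at most one pair
$(k,k')$. The intervals $[r_1,r_2]$ have overlap $O(\log(1/\tau))$, and $\log n_i$
increases by at most $\log|\Lambda|$ in all. So a given term is removed
$O(\log^2(1/t))$ times. By \eqref{list} the number of runs is
$O(t^{-11}\log^2(1/t))$, which proves the claim.

Let $\cA_t(x,z)$ contain the largest admissible scale of each run that has one.
Whether $k\in\cA_t(x,z)$ is decided by $x$ and $I_{k-1}(z)$, so this family is
local.

{\em Iteration.} Let $\mathcal B$ be any local family with
$|\mathcal B(x,z)|\lesssim t^{-12}$. If all scales are tame, \eqref{quiet} gives
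$$\max_{\mathcal B}H_k\leq\max_{\cA_t}H_k+Ct+
2\Big(\sum_{k\in\mathcal B\cup\cA_t,\ k\text{ tame}}|H_k-\widetilde H_k|^2\Big)^{1/2}.$$
By locality and \eqref{error}, the sum in parentheses has expectation
$O(t^{14}t^{-12})$. On the remaining set, of probability at most $2t$, we use
$H_k\leq1$. Thus
$$\E\max_{\mathcal B}H_k\leq\E\max_{\cA_t}H_k+Ct .$$
Put $t_s=2^{-s}t_0$ and choose $S$ with $m\leq t_S^{-12}$. Apply the last inequality
with $t=t_S$ and $\mathcal B$ the family of all admissible scales. Then apply it
with $t=t_s$ and $\mathcal B=\cA_{t_{s+1}}$ for $s=S-1,\dots,0$. The errors add up
to $O(t_0)$, and we take $\cA=\cA_{t_0}$.
\end{proof}

\subsection{Transference}

We can now prove Theorem \ref{th4}.

\begin{proof}
First let $f$ and $g_x$ be as in Lemma \ref{few}. Apply Lemma \ref{select} to
$f/\lambda$ and $g_x/\sigma$ with $t_0=1/(\lambda\sigma)$. Let $E_{k,x}$ be the set
of $z$ for which $k$ is the least scale attaining the maximum over $\cA(x,z)$. By
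locality, \eqref{K} holds with $K\lesssim(\lambda\sigma)^{12}$. Since
$H_k\leq2B_k$, Lemma \ref{few} gives
$$\E_{x,z}\max_{k\text{ admissible}}H_k(f,g_x)\lesssim
\ell:=\log\lambda\,\log\sigma\,\log(\lambda\sigma).$$
This remains true if we translate the dyadic grids for $x$ and for $z$. Choose the
two translations independently at random. For given $x$, $z$ and $k\leq m-3$, the
scale $k+1$ is admissible with probability $1/4$. When it is, the average over
$1\leq n\leq2^k$ is at most $2H_{k+1}$. Using this for the best $k$ at each $(x,z)$,
we get
\begin{equation}\label{cyclic}
\E_{x,z}\max_{0\leq k\leq m-3}2^{-k}\sum_{n=1}^{2^k}f(x+n)g_x(z+n)\lesssim\ell .
\end{equation}

For a nonnegative sequence $c=(c_1,\dots,c_L)$ define
$$[c]=\sup\ \Big(\frac1\sigma+\int g\,d\nu\Big)^{-1}
\int\max_{2^k\leq L}2^{-k}\sum_{n=1}^{2^k}c_ng(S^ny)\,d\nu(y),$$
where the supremum is over all systems and all $0\leq g\leq\sigma$. Let $[c]_N$ be
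the same supremum for the shift on $\Z_N$ alone. Both are continuous functions of
$c$. Apply the definition of $[c]_N$ to the sequence $g(S^jy)$, $0\leq j<N$, and
integrate in $y$. This gives $(1-L/N)[c]\leq[c]_N$.

If $0\leq f\leq\lambda$ on $\Z_N$, then $f/(\lambda^{-1}+\E f)$ has mean at most $1$
and is bounded by $\lambda^2$. We normalize each $g_x$ in the same way. So for
$N\geq8L$, \eqref{cyclic} implies
$$\E_x\big[(f(x+n))_{n\leq L}\big]_N\lesssim\ell\,(\lambda^{-1}+\E f).$$
Now let $f$ be the function on $X$. Apply this inequality to the sequence $f(T^jx)$,
$0\leq j<N$, integrate in $x$, and let $N\to\infty$. We obtain
$$\int\big[(f(T^nx))_{n\leq L}\big]\,d\mu(x)
\lesssim\ell\Big(\frac1\lambda+\int f\,d\mu\Big).$$
The integrand increases with $L$. An average of nonnegative terms is at most twice
the next average of dyadic length. So we may take for $W$ twice the limit of the
integrand.
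\end{proof}

\section{Proof of Theorem \ref{th3}}\label{sec3}

We identify $\T$ with $[0,1)$, and write $F^*$ for the decreasing rearrangement of
$F$ on $[0,1)$.

\subsection{Basic rotations}

\begin{lemma}\label{basic}
Let $K\geq2$ be an integer, $\rho=K^{-2K^2}$ and $0<p\leq1$. Let $F\geq0$ be a
bounded random variable with $0<\PP(F>0)\leq p\rho$. There are ergodic torus
rotations $(X,\mu,T)$ and $(Y,\nu,S)$, a function $f$ distributed as $F$, and a set
$\Gamma\subset X$ with $\mu(\Gamma)\geq p/4$, having the following property. For
each $x\in\Gamma$ there is a set $V_x\subset Y$ with $\nu(V_x)=2/K$ and
$$M_x(f,\I_{V_x})(y)\geq\frac{\E F}{5p}\qquad\text{for all }y\in Y.$$
\end{lemma}

\begin{proof}
Let $Y=\T^{K^2}$, with coordinates $w_{j,b}$, $1\leq j\leq K$, $0\leq b<K$. For a
word $c\in\{0,\dots,K-1\}^K$ let $\Delta(c)\subset Y$ be the box
$$w_{j,b}\in K^{-1}\I_{\{b=c_j\}}+[0,K^{-2})\qquad\text{for all }j,b .$$
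It has measure $\rho$. Put $\chi_c(w)=\sum_jw_{j,c_j}\in\T$. If the words $c$ and
$c'$ agree in exactly $l$ places, then
\begin{equation}\label{agree}
\chi_c(w)\in l/K+[0,1/K)\qquad\text{for all }w\in\Delta(c').
\end{equation}

The points of $X=\T^{K+1}\times\T\times Y$ are written $x=(u_0,\dots,u_K,v,w)$. The
word of $x$ is $c(x)=(\lfloor Ku_j\rfloor)_{j=1}^K$. Define
$$f(x)=\I_{[0,p)}(u_0)\,\I_{\Delta(c(x))}(w)\,F^*(p\rho v).$$
Since $F^*$ vanishes beyond $p\rho$, this function is distributed as $F$.

The map $T$ is the rotation by $(\omega_0,\dots,\omega_K,\omega,\zeta)$, and $S$ is
the rotation by $\zeta$. All the frequencies, together with $1$, are taken
rationally independent. The $\omega_j$ will be of very different sizes, so that the
length of an average determines how many letters of the word stay fixed. We first
choose $\omega$ and $\zeta$. Then we choose, in the order
$$\omega_K,\ N_{K-1},\ \omega_{K-1},\ \dots,\ \omega_1,\ N_0,\ \omega_0,$$
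positive frequencies and integers subject to two requirements.

The first is that
\begin{equation}\label{slow}
N_l\,\omega_j\leq p/(2K^2)\qquad\text{for }0\leq j\leq l\leq K-1 .
\end{equation}
For the second, consider for each word $c$ the function of
$(u_{l+1},\dots,u_K,v,w)$ given by
$$\Phi_{l,c}=F^*(p\rho v)\,
\I_{\Delta(c_1,\dots,c_l,\lfloor Ku_{l+1}\rfloor,\dots,\lfloor Ku_K\rfloor)}(w)
\prod_{j>l}\I_{\{\lfloor Ku_j\rfloor\neq c_j\}} .$$
It is Riemann integrable, and its integral is $(1-1/K)^{K-l}\,\E F/p\geq\E F/(4p)$.
When $N_l$ is to be chosen, the rotation of these coordinates is already fixed, and
it is uniquely ergodic. We take $N_l$ so large that the average of each $\Phi_{l,c}$
over the times $1,\dots,N_l$ is at least $\E F/(5p)$, from every starting point.

Let $\Gamma$ be the set where $u_0<p/2$ and the fractional part of $Ku_j$ is less
than $1-1/(2K)$ for $j=1,\dots,K$. Then $\mu(\Gamma)\geq p/4$. Fix $x\in\Gamma$, with
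last coordinate $w$ and word $c$, and put
$$V_x=\{y:\chi_c(y)\in[0,2/K)\}.$$
Given $y$, choose $0\leq l<K$ with $\chi_c(y-w)+l/K\in[0,1/K)$ modulo $1$.

Let $1\leq n\leq N_l$. By \eqref{slow}, the coordinate $u_0$ of $T^nx$ is still in
$[0,p)$, and the first $l$ letters of $c(T^nx)$ are those of $c$. Suppose that
$\Phi_{l,c}(T^nx)\neq0$. Then $f(T^nx)=\Phi_{l,c}(T^nx)$, and the words $c(T^nx)$ and
$c$ agree in exactly $l$ places. By \eqref{agree},
$$\chi_c(S^ny)=\chi_c(y-w)+\chi_c(w+n\zeta)\in[0,2/K).$$
Hence $f(T^nx)\I_{V_x}(S^ny)\geq\Phi_{l,c}(T^nx)$ for all $1\leq n\leq N_l$. Averaging
in $n$ proves the lemma.
\end{proof}

\subsection{The product system}

Here and in the next section $\lambda_i=2^{2^i}$. A nonnegative function $F$ is split
into the parts
\begin{equation}\label{parts}
F_0=F\,\I_{\{F\leq2\}},\qquad F_i=F\,\I_{\{\lambda_{i-1}<F\leq\lambda_i\}}\quad(i\geq1).
\end{equation}
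We now prove Theorem \ref{th3}.

\begin{proof}
Choose $\kappa<\kappa'<1/2$ and put
$$K_i=\lceil2^{\kappa'i}\rceil,\qquad s_i=2^{\kappa(i+1)},\qquad h_i=\gamma(s_i).$$
The hypothesis gives $\sum h_i\E F_i=\infty$. So there are numbers $a_i\to\infty$,
$1\leq a_i\leq i$, for which
$$p_i=\min(1,h_i\E F_i/a_i)\qquad\text{satisfy}\qquad\sum p_i=\infty .$$
For large $i$ we have $p_i\geq\E F_i/i$. As $K_i^2\log K_i=o(2^i)$, for large $i$ we
also have
$$\PP(F_i>0)\leq\frac{\E F_i}{\lambda_{i-1}}\leq p_iK_i^{-2K_i^2},
\qquad\sum_{i'\geq i}\frac2{K_{i'}}\leq\frac1{s_i}.$$
Keep only those large $i$ for which $\E F_i>0$. Apply Lemma \ref{basic} to $K_i$,
$p_i$ and $F_i$, and call the resulting objects $f^{(i)}$, $\Gamma_i$ and $V_{i,x}$.
Let $X$ and $Y$ be the products of the resulting systems. The frequencies can be
chosen rationally independent for all $i$ together, so both products are ergodic.

Put $\varphi=\sup_if^{(i)}$. The sets $\Gamma_i$ are independent. By the
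Borel--Cantelli lemma, a.e.\ $x$ lies in infinitely many of them. For such an $x$ let
$$g=\sup_{i:\,x\in\Gamma_i}h_i\I_{V_{i,x}} .$$
If $h_i>\gamma(s)$, then $s_i>s$. Hence
$\nu\{g>\gamma(s)\}\leq\sum_{s_i>s}2/K_i\leq1/s$, and $g\in L_\gamma$. Whenever
$x\in\Gamma_i$,
$$M_x(\varphi,g)\geq\frac{h_i\E F_i}{5p_i}\geq\frac{a_i}5 .$$
So $M_x(\varphi,g)=\infty$ everywhere.

It remains to correct the distribution. For $t>0$ we have
$\mu\{\varphi>t\}\leq\sum_i\PP(F_i>t)\leq\PP(F>t)$, so $\varphi^*\leq F^*$. Add to $X$
one more circle, with coordinate $v'$ and an independent frequency. Set
$$U(x,v')=\mu\{\varphi>\varphi(x)\}+v'\mu\{\varphi=\varphi(x)\}.$$
This variable is uniform, and $\varphi=\varphi^*(U)$ a.e. Thus $f=F^*(U)$ is
distributed as $F$, and $f\geq\varphi$ a.e. Each single average $A_N(f,g)$ is finite
a.e., so the averages have upper limit $\infty$.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}\label{sec4}

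We may assume $f,g\geq0$. Split both as in \eqref{parts}, and put
$m_i=\lambda_i^{-1}+\int f_i\,d\mu$. Let $W_{ij}$ be the function of Theorem \ref{th4}
for $f_i$, with $\lambda=\lambda_i$ and $\sigma=\lambda_j$. Then
$\int W_{ij}\,d\mu\lesssim4^{i+j}m_i$. So
$$C(x)=\sum_{i,j}\frac{W_{ij}(x)}{(i+1)^2(j+1)^24^{i+j}m_i}$$
is finite a.e. Summing the conclusion of Theorem \ref{th4} over the parts $g_j$, we
find that for $\beta>2$, in every system $(Y,\nu,S)$,
\begin{equation}\label{orl}
\int M_x(f_i,g)\,d\nu\leq C_\beta\,C(x)(i+1)^24^im_i
\Big(1+\int g\log^\beta(2+g)\,d\nu\Big).
\end{equation}
The left side is homogeneous in $g$. Hence, for each $r>1$,
\begin{equation}\label{leb}
\int M_x(f_i,g)\,d\nu\leq C_r\,C(x)(i+1)^24^im_i\,\|g\|_r .
\end{equation}

\begin{lemma}\label{conv}
Let $h_i\geq0$ satisfy $\sum h_i\int f_i\,d\mu<\infty$. For a.e.\ $x$ the following
holds in every system $(Y,\nu,S)$. If $g\geq0$ is integrable and
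\begin{equation}\label{sum}
\sum_i\int M_x\big(f_i,g\I_{\{g>h_i\}}\big)\,d\nu<\infty,
\end{equation}
then $A_N(f,g)(x,y)$ converges for a.e.\ $y$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the $\sigma$-field of $T$-invariant sets. Take $x$ such that, for
every $I$, Bourgain's theorem applies at $x$ to the bounded function
$\sum_{i\leq I}f_i$, and Birkhoff's theorem applies at $x$ to the integrable function
$\psi_I=\sum_{i>I}h_if_i$. We may also require that
$\E(\psi_I\mid\mathcal I)(x)\to0$. For a.e.\ $y$, the upper and lower limits of
$A_N(f,g)(x,y)$ then differ by at most
$$\E(\psi_I\mid\mathcal I)(x)+\sum_{i>I}M_x\big(f_i,g\I_{\{g>h_i\}}\big)(y).$$
By \eqref{sum} this is finite and tends to $0$ as $I\to\infty$, for a.e.\ $y$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

\begin{proof}
By the assumption on $\gamma$, the functions $\gamma(s^b)$ and $\gamma(s)$ are
comparable for each fixed $b>0$. So if \eqref{crit} fails, Theorem \ref{th3} applies
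with $\kappa=1/4$ and gives an $f$ that is not good.

Suppose that \eqref{crit} holds, and take $h_i=\gamma(2^{12i})$. For $i\geq2$ this is
at most a constant times $\gamma(2^{i-1})$, and $\log(2+f)\geq2^{i-1}$ where
$f_i\neq0$. Hence $\sum h_i\int f_i\,d\mu<\infty$.

Let $g\in L_\gamma$, scaled so that $\nu\{g>\gamma(s)\}\leq1/s$. The assumption on
$\gamma$ bounds $\gamma(s)$ by a multiple of a power of $\log(2s)$, so $g\in L^4$.
By H\"older's inequality,
$$\|g\I_{\{g>h_i\}}\|_2\leq2^{-3i}\|g\|_4 .$$
The $m_i$ are bounded, so \eqref{leb} with $r=2$ gives \eqref{sum}. By Lemma
\ref{conv}, $f$ is good for $L_\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}

\begin{proof}
Since $f\in L(\log L)^\alpha$, we have $\sum2^{\alpha i}m_i<\infty$.

For (a) take $h_i=0$. Then \eqref{sum} follows from \eqref{orl}, because $\alpha>2$.

For (b) take $h_i=2^{\alpha i}$, and choose $1<r<q$ with $\alpha q/r>2$. If
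$\|g\|_q\leq1$, then $\|g\I_{\{g>h_i\}}\|_r\leq h_i^{1-q/r}$. The numbers $m_ih_i$ are
bounded. So by \eqref{leb} the $i$th term of \eqref{sum} is at most a constant times
$C(x)(i+1)^22^{(2-\alpha q/r)i}$, which is summable.

In both cases Lemma \ref{conv} completes the proof.
\end{proof}

\section{The Return Times Theorem and the counting problem}\label{sec5}

The failure for $(L^1,L^1)$ found in \cite{ABM} is already visible in the last term
$f(T^nx)g(S^ny)/n$ of the averages. By a theorem of Assani \cite{A}, recalled in
\cite[Section 3]{ABM}, this term tends to zero for all $g\in L^1$ exactly when
$$\sup_n\frac1n\,\#\Big\{k:\frac{f(T^kx)}k>\frac1n\Big\}<\infty .$$
Demeter and Quas \cite{DQ} proved that this holds a.e.\ when $f\in L\log\log L$.

Theorem \ref{th3} shows that the counting function is not the only obstruction. For
$0<\alpha<1/2$ it gives an $f\in L(\log L)^\alpha$ whose counting function is finite
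a.e., but whose return times averages are unbounded for suitable $g\in L^q$, with some
$q>1$. For the full averages, Theorem \ref{th1} gives $L\log\log L$ a different role:
it consists of exactly those distributions that are always good for $\exp L$.

\end{document}
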